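# Eigenvalues of Brownian Motions on $\mathrm{GL}(2^n,\mathbb C)$ with $p$-Body Noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how nonlocal the noise driving a matrix Brownian motion must be for the eigenvalues to follow the Brown measure of its limit. The noise is a sum of independent Gaussian matrices, each acting on $p$ of the $n$ factors of $(\mathbb C^2)^{\otimes n}$. If $p^2/n\to\lambda\in(0,\infty]$, the empirical law of eigenvalues converges almost surely to the Brown measure of a $q$-deformed multiplicative Brownian motion, where $q=e^{-3\lambda/4}$. If $p^2/n\to0$, the corresponding statement is false. The same threshold governs noncommutative polynomials in Śniady's matrix model of $q$-Gaussian variables. The endpoint $p=n$ recovers the recent theorems on Biane's conjecture and on polynomials in GUE matrices. The main ingredient is a Wegner estimate that uses neither freeness nor unitary invariance.

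## 1. Introduction

This paper locates the point at which the Brown measure stops describing eigenvalues, along a family of matrix models that runs from free probability to classical probability.

Write $\mu_M$ for the empirical law of eigenvalues of a matrix $M$. If $M_\infty$ is a square-integrable operator affiliated with a tracial von Neumann algebra, its **Brown measure** $\mu_{M_\infty}$ is the probability measure whose logarithmic potential at $z$ is the trace of $\log|M_\infty-z|$ [15]. When random matrices $M_n$ converge to $M_\infty$ in $*$-distribution, one expects $\mu_{M_n}\to\mu_{M_\infty}$. This holds after a suitable Ginibre perturbation [23], but without one it requires control of small singular values.

Following the circular law [24], such control has been obtained for increasingly rich models. Brailovskaya, Cook, Kemp and Parraud [5] treated the unitarily invariant Brownian motions on $\mathrm{GL}(N,\mathbb C)$, settling a conjecture of Biane [3]. Han [16] treated polynomials in Ginibre matrices, after the quadratic case [9]. Collins, Kitagawa, Miyagawa, Yuan and Zhong [8] treated all polynomials in GUE matrices, and Han [17] extended their result to Wigner matrices with bounded densities. In these works the limit is built from freely independent variables, and there are of order $N^2$ independent sources of noise of comparable strength.

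The random operators of many-body physics are sums of terms acting on $p$ out of $n$ tensor factors, and in general they have neither property. Their Hermitian theory has a transition at $p\asymp\sqrt n$, where the limits are $q$-Gaussian [22, 13, 21]. Their non-Hermitian spectra have been studied numerically [14], but we know of no earlier eigenvalue limit theorem in this regime. We show that the Brown measure is the correct limit throughout the transition, and that it is incorrect below it.

### 1.1. Brownian Motions with $p$-Body Noise

Let $N=2^n$ and identify $\mathbb M_N$ with $\mathbb M_2^{\otimes n}$. Let $p=p_n\le n$ be integers tending to infinity. Throughout,
$$\gamma=p/n,\qquad \lambda_n=p^2/n\to\lambda\in[0,\infty],\qquad q=e^{-3\lambda/4}.$$
Let $\mathbf A$ be a random subset of $[n]$. In the **local ensemble**, $\mathbf A$ is uniform among sets of size $p$. In the **binomial ensemble**, it contains each site independently with probability $\gamma$. Following Śniady [22], put
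$$X=\sum_{A\subset[n]}\mathbb P(\mathbf A=A)^{1/2}\,G_A. \tag{1.1}$$
Here the $G_A$ are independent, and $G_A$ is a GUE matrix acting on the factors in $A$, normalized by $\mathbb EG_A^2=I$. For $p=n$, both ensembles are the GUE.

Let $X_1(t),X_2(t)$ be independent matrix Brownian motions with the law (1.1) at time $1$. For real $a,b,\theta$ set
$$W=e^{i\theta}(aX_1+ibX_2),\qquad \rho=a^2+b^2>0,\qquad \zeta=e^{2i\theta}(a^2-b^2).$$
The associated Brownian motion on $\mathrm{GL}(N,\mathbb C)$ solves
$$dB=B\,dW+\tfrac{\zeta}{2}B\,dt,\qquad B(0)=I. \tag{1.2}$$
For $p=n$ these are the processes of [5]. In the local ensemble with $p=o(n)$, the noise spans a space of dimension only $N^{o(1)}$.

Standard **$q$-Gaussian variables** $x_1,x_2,\dots$ [4] have moments
$$\tau_q(x_{j_1}\cdots x_{j_k})=\sum_\pi q^{\mathrm{cr}(\pi)},$$
where $\pi$ runs over pairings of equal indices and $\mathrm{cr}$ counts crossings. They are bounded for $q<1$, free for $q=0$, and classical for $q=1$. Replacing $X_1,X_2$ in (1.2) by $q$-Brownian motions gives the process $b_q(t)$; see Section 2.2.

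### 1.2. Main Results

**Theorem 1.1 (Brownian motion).** *Consider either ensemble, and fix $t>0$.*

*(a) If $\lambda>0$, then almost surely $\mu_{B(t)}\to\mu_{b_q(t)}$ weakly.*

*(b) Suppose $\liminf\gamma>0$. Let $B_0=B_0^{(n)}$ be deterministic matrices with $\sup_n\frac1N\mathrm{Tr}|B_0|^r<\infty$ for every $r\ge1$. If the expected $*$-moments of $B_0B(t)$ converge to those of a bounded operator $M_\infty$, then almost surely $\mu_{B_0B(t)}\to\mu_{M_\infty}$ weakly.*

In particular, the limit law computed in [11] holds for all $p\gg\sqrt n$. Part (b) with $p=n$, conditionally on $B_0$, is the main theorem of [5].

**Theorem 1.2 (Polynomials).** *Let $X_1,\dots,X_d$ be independent matrices from the binomial ensemble, with $\lambda>0$. For every noncommutative polynomial $R$ with complex coefficients, almost surely*
$$\mu_{R(X_1,\dots,X_d)}\to\mu_{R(x_1,\dots,x_d)}\quad\text{weakly}.$$

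For $p=n$ this is the convergence theorem of [8]. The hypothesis $\lambda>0$ is necessary in both theorems.

**Theorem 1.3 (Failure below the threshold).** *There are absolute constants $c,t_0>0$ with the following property. In either ensemble, if $\lambda_n\le1$ and $(\rho,\zeta)=(1,0)$, then*
$$\mathbb E\!\int|z|^2\,d\mu_{W(1)}\le1-c,\qquad \mathbb E\!\int|z-1|^2\,d\mu_{B(t)}\le(1-c)t\quad(t\le t_0).$$

When $\lambda=0$, the limits of $W(1)$ and $B(t)$ in $*$-distribution are $\xi$ and $e^{\sqrt t\xi}$, where $\xi$ is a standard complex Gaussian variable. Their Brown measures are their laws, for which the two integrals equal $1$ and $e^t-1$. By Fatou's lemma, Theorems 1.1(a) and 1.2 therefore fail for every sequence with $\lambda=0$. It also follows that the Brown measure of $(x_1+ix_2)/\sqrt2$ does not tend to the law of $\xi$ as $q\uparrow1$.

The hypothesis of Theorem 1.1(b) is sharp as well (Proposition 6.2). Thus the threshold is $p\asymp\sqrt n$ for the process started at the identity, and $p\asymp n$ for arbitrary initial conditions.

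### 1.3. Ideas of the Proof

As in [5], we use Hermitization and treat the mesoscopic and the smallest singular values separately. The first task is the central one.

Let $P$ and $Q$ be approximate projections onto the kernel and cokernel of the shifted matrix. Convexity of the trace norm shows that the noise has almost no matrix elements between $P$ and $Q$ (Lemma 3.1). We want to conclude that $P$ and $Q$ are small. A spectral gap for the covariance map of the noise would suffice, but the gap is only $\gamma$. However, the slow modes of this map involve few tensor factors, and concentration of measure shows that $P$ has almost no component along them (Lemma 3.2). On the remaining modes the gap is of order $\min(1,p^2/n)$. This is where the threshold appears.

Lemma 3.3 turns this restricted gap into a substitute for reverse hypercontractivity [2]. For polynomials we then lower the degree, an idea from the regularity theory of free variables [19, 7, 1]. The smallest singular values need only crude bounds. These come from a quantitative Hörmander estimate for Brownian motion, and from a bordering argument for polynomials. The latter uses the reduction to irreducible pencils from [16].

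For Theorem 1.3 we conjugate by an exponential of $[W,W^*]/\lambda_n$. Conjugation in this direction is a classical way to reduce the Hilbert–Schmidt norm of a matrix [12]. We show that the reduction stays of order one even though the commutator tends to zero.

### 1.4. Directions for Future Work

We do not identify the limit for $\lambda=0$, nor prove that it exists. We also have no closed formula for the limit when $0<q<1$. Theorem 1.2 should hold in the local ensemble, where the only missing step is the polynomial case of Proposition 4.2. Models in which every Pauli or Majorana string has exactly the same length, such as the SYK model, are not covered.

## 2. Preliminaries and Background

We write $\mathrm{tr}$ for the normalized trace, $\tau=\mathbb E\,\mathrm{tr}$, and $\|F\|_r=\tau(|F|^r)^{1/r}$. The operator norm is $\|F\|$, and the singular values are $s_1(F)\ge s_2(F)\ge\cdots$. Constants $C,c>0$ may depend on fixed data such as $t,z,\rho,\lambda,R$, but not on $n$ or $\varepsilon$. In Sections 4 and 5, $n$ is assumed large.

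### 2.1. Pauli Strings

A **string** $\sigma$ is a tensor product of $n$ matrices, each the identity or a Pauli matrix. Its support is the set of non-identity factors, and $|\sigma|$ is the size of the support. Strings are Hermitian unitaries, they form an orthonormal basis of $\mathbb M_N$, and any two commute or anticommute. With independent standard Gaussians $g_\sigma$,
$$X=\sum_\sigma\sqrt{w(\sigma)}\,g_\sigma\sigma,\qquad w(\sigma)=\mathbb E\big[4^{-|\mathbf A|}\mathbf 1\{\operatorname{supp}\sigma\subset\mathbf A\}\big].$$
In particular, conjugation by a string preserves the law of $X$.

The function $w$ is a probability distribution and is nonincreasing in $|\sigma|$. Under $w$, the length $|\sigma|$ is binomial with mean $3p/4$. Chernoff's bound and the definition of $w$ give, respectively,
$$w\{|\sigma|\le p/2\}\le e^{-p/24},\qquad w(\sigma)\ge N^{-4}\ \text{ if }|\sigma|\le2\le p. \tag{2.1}$$

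Let $E_AF$ be the average of $\sigma F\sigma$ over strings supported in $A$. Thus $E_A$ fixes the strings whose supports avoid $A$, and annihilates the others. The **covariance map** of $X$ is
$$\eta(F)=\sum_\sigma w(\sigma)\sigma F\sigma=\sum_A\mathbb P(\mathbf A=A)E_AF.$$

### 2.2. The Large-$n$ Limit

We recall Śniady's computation [22], including the endpoint values of $\lambda$. By Wick's formula, $\tau(X_{j_1}\cdots X_{j_k})$ is a sum over pairings of equal indices. Each chord of a pairing carries an independent copy of $\mathbf A$ and a uniform string supported there. The pairing contributes the expected product of the commutation signs of its crossing chords. In particular, all moments are bounded uniformly in $n$.

Condition on the sets. The contribution has modulus at most $4^{-|A\cap A'|}$ for any two crossing chords with sets $A,A'$. If no site lies in three sets, it equals the product of these numbers over all crossings. For $\lambda<\infty$, triple intersections disappear and the sizes $|A\cap A'|$ become independent Poisson variables of mean $\lambda$. For $\lambda=\infty$, these sizes tend to infinity in probability. In both cases the contribution tends to $q^{\mathrm{cr}(\pi)}$.

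Since $\sum w(\sigma)\sigma^2=I$, the Itô isometry reads $\|\int F\,dW\|_2^2=\rho\int\|F\|_2^2\,ds$. Consequently
$$B(t)=e^{\zeta t/2}\sum_{k\ge0}I_k,\qquad I_k=\int_{s_1<\dots<s_k<t}dW(s_1)\cdots dW(s_k),\qquad \|I_k\|_2^2=\frac{(\rho t)^k}{k!}. \tag{2.2}$$
For the same reason, the Euler products $\prod(I+\Delta W+\frac\zeta2\Delta t)$ converge to $B(t)$ in $\|\cdot\|_2$, uniformly in $n$. The corresponding products of $q$-Brownian increments are therefore Cauchy in $L^2(\tau_q)$. Their limit is $b_q(t)$; see [10] for the stochastic calculus.

Itô's formula and Hölder's inequality give $\frac d{dt}\tau(|B|^{2k})\le C_k\tau(|B|^{2k})$, so every $\|B(t)\|_r$ is bounded in $n$. Hence the $*$-moments of $B(t)$ converge to those of $b_q(t)$.

Let $M_n$ and $M_\infty$ be the matrix and its limit in Theorem 1.1 or 1.2. For fixed $z$ and $\varepsilon>0$,
$$\tau\log(|M_n-z|^2+\varepsilon^2)\longrightarrow\tau_\infty\log(|M_\infty-z|^2+\varepsilon^2), \tag{2.3}$$
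where $\tau_\infty$ is the limiting trace. For bounded $M_\infty$ this follows from convergence of moments. It passes from Euler products to $B(t)$ because both sides are Lipschitz in $L^2$.

### 2.3. Gaussian Calculus

Write $\nabla_{j,\sigma}$ for the derivative with respect to the Gaussian coefficient of $\sigma$ in $X_j$. For Brownian functionals it is the Malliavin derivative, and $j$ ranges over $\{1,2\}\times[0,t]$. In both cases $\int dj$ denotes summation or integration over $j$. With $B(s,t)=B(s)^{-1}B(t)$,
$$\nabla_{(l,s),\sigma}B(t)=c_l\sqrt{w(\sigma)}\,B(s)\sigma B(s,t),\qquad |c_1|^2+|c_2|^2=\rho. \tag{2.4}$$

Let $\mathcal N$ be the operator that multiplies the $k$th Wiener chaos by $k$. We use the following facts; for the first three see [20].

- **Poincaré inequality:** $\operatorname{Var}f\le\mathbb E\int\sum_\sigma|\nabla_{j,\sigma}f|^2\,dj$.
- **Integration by parts:** for smooth $\Phi$ with bounded first and second derivatives,
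$$\mathbb E\,d\Phi(H)[\mathcal NH]=\mathbb E\int\sum_\sigma d^2\Phi(H)[\nabla_{j,\sigma}H,\nabla_{j,\sigma}H]\,dj.$$
- **Hypercontractivity:** for a Hilbert-space-valued variable in the chaoses of order at most $k$, the $L^4$ norm is at most $3^{k/2}$ times the $L^2$ norm.
- **Carbery–Wright inequality** [6]: if $f$ is a nonzero complex polynomial of degree at most $D$ in a standard real Gaussian vector $\xi$, then $\mathbb P\big(|f(\xi)|\le u^D(\mathbb E|f(\xi)|^2)^{1/2}\big)\le CDu$ for $u>0$.

All functionals below are smooth, with derivatives in every $L^r$.

## 3. Three Dimension-Free Estimates

For a square matrix $M$ and $\varepsilon\in(0,1]$, put
$$P=\varepsilon^2(M^*M+\varepsilon^2)^{-1},\qquad Q=\varepsilon^2(MM^*+\varepsilon^2)^{-1},\qquad \delta(M,\varepsilon)=\tau(P^2)=\tau(Q^2).$$
Then $\|MP\|,\|QM\|\le\varepsilon$. The expected number of singular values of $M$ in $[0,\varepsilon]$ is at most $4N\delta(M,\varepsilon)$.

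**Lemma 3.1.** *We have $\displaystyle\int\sum_\sigma\|Q(\nabla_{j,\sigma}M)P\|_2^2\,dj\le\varepsilon\|\mathcal NM\|_2$.*

*Proof.* Let $H=\left(\begin{smallmatrix}0&M\\M^*&0\end{smallmatrix}\right)$, $\varphi(x)=\sqrt{x^2+\varepsilon^2}$ and $f(x)=\varepsilon^2/(x^2+\varepsilon^2)$. The function $\varphi''=f^{3/2}/\varepsilon$ attains its minimum over any interval at an endpoint. Hence
$$\frac{\varphi'(x)-\varphi'(y)}{x-y}\ge\frac{f(x)^2f(y)^2}{\varepsilon}.$$
In an eigenbasis of $H$, these divided differences are the coefficients of the Hessian of $\Phi=\operatorname{Tr}\varphi$. Therefore
$$d^2\Phi(H)[E,E]\ge\varepsilon^{-1}\operatorname{Tr}|f(H)Ef(H)|^2,\qquad f(H)=Q\oplus P.$$
Since $|\varphi'|\le1$, we also have $d\Phi(H)[\mathcal NH]\le2\operatorname{Tr}|\mathcal NM|$. Integration by parts finishes the proof. ∎

Call a random matrix $F$ **$\Lambda$-regular** if
$$\nabla_{j,\sigma}F=\sqrt{w(\sigma)}\sum_aU_{j,a}\sigma V_{j,a},\qquad\int\Big(\sum_a\|U_{j,a}\|_4\|V_{j,a}\|_4\Big)^2dj\le\Lambda^2,$$
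where $U_{j,a},V_{j,a}$ do not depend on $\sigma$.

The matrices $M=R(X)-z$ and $M=B_0B(t)-z$ are $C$-regular, and so is $M^*M$. The identity
$$\nabla P=-\varepsilon^{-2}P\big((\nabla M)^*M+M^*\nabla M\big)P$$
shows that $P^2$ is $C/\varepsilon$-regular. In the polynomial case, this remains true after multiplying $P^2$ on either side by fixed monomials in the $X_j$.

**Lemma 3.2.** *If $F$ is $\Lambda$-regular, then $\displaystyle\sum_{|\nu|\le p/2}\operatorname{Var}\mathrm{tr}(\nu F)\le2e^{-p/24}\Lambda^2$.*

*Proof.* By the Poincaré inequality, the sum is at most
$$\int\sum_{|\nu|\le p/2}\sum_\sigma w(\sigma)\,\mathbb E\Big|\sum_a\mathrm{tr}(\nu U_{j,a}\sigma V_{j,a})\Big|^2dj.$$
For the terms with $|\sigma|\le p/2$, sum over $\nu$ by Bessel's inequality. For the other terms, use $w(\sigma)\le w(\nu)$ and sum over $\sigma$ by Bessel's inequality. By Hölder's inequality, each part is at most $w\{|\sigma|\le p/2\}\Lambda^2$. Now apply (2.1). ∎

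Fix $\lambda_0>0$, and call a string **short** if $\gamma|\sigma|\le\lambda_0$. The short part of a matrix is its orthogonal projection onto the span of the short strings. This projection and the maps $E_A,\eta$ act entrywise on $\mathbb M_k\otimes\mathbb M_N$.

**Lemma 3.3.** *Let $F,G$ be random positive semidefinite elements of $\mathbb M_k\otimes\mathbb M_N$ with $\|F\|_3,\|G\|_3\le C_0$. Let $F_0,G_0\in\mathbb M_k$ be obtained by applying $\tau$ entrywise, and let $e^{-p}\le\varepsilon\le1$. Suppose that $\tau(\eta(F)G)\le C_0\varepsilon$, and that the short part of $F-F_0\otimes I$ has $L^2$ norm at most $C_0\varepsilon$. Then*
$$\mathrm{tr}(F_0G_0)\le C\exp\big(-c\sqrt{\log(1/\varepsilon)}\big),$$
*where $C,c$ depend only on $C_0$ and $\lambda_0$.*

*Proof.* **Step 1: weaker noise also fails to connect $F$ and $G$.** Put $\mathfrak a(F,G)=\tau(F^{1/2}G^{1/2})$. The Cauchy–Schwarz inequality gives $\mathfrak a(F,G)\le\tau(FG)^{1/2}$ and
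$$\tau(FG)\le\|F^{1/4}G^{1/4}\|_2\|G^{3/4}F^{3/4}\|_2\le\mathfrak a(F,G)^{1/2}\|F\|_3^{3/4}\|G\|_3^{3/4}.$$
Lieb's theorem [18] says that $\mathfrak a$ is jointly concave. Since $E_A$ is an average of unitary conjugations, applying it to both arguments cannot decrease $\mathfrak a$. Hence, for $A'\subset A$,
$$\tau(E_{A'}(F)G)\le C\mathfrak a(E_{A'}F,G)^{1/2}\le C\mathfrak a(E_AF,E_AG)^{1/2}\le C\tau(E_A(F)G)^{1/4}.$$

Define $T_u\sigma=e^{-u\gamma|\sigma|/2}\sigma$. For $u\in[0,1]$, this map is the average of $E_{\mathbf A'}$, where $\mathbf A'$ contains each site independently with probability $1-e^{-u\gamma/2}\le\gamma/2$. In the binomial ensemble we can couple the sets so that $\mathbf A'\subset\mathbf A$. In the local ensemble we can do so unless $|\mathbf A'|>p$, which has probability at most $e^{-p/6}$. Jensen's inequality gives
$$0\le\tau(T_u(F)G)\le C\varepsilon^{1/6}\qquad(0\le u\le1).$$

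**Step 2: analytic continuation.** Let $F'$ be $F$ minus its short part, and set
$$h(u)=\mathrm{tr}(F_0G_0)+\tau(T_u(F')G).$$
This function is entire. Step 1 and the hypothesis on the short part give $|h|\le C\varepsilon^{1/6}$ on $[0,1]$. Since $F'$ contains no short strings,
$$|h(u)-\mathrm{tr}(F_0G_0)|\le Ce^{-\lambda_0\operatorname{Re}u/2}\qquad(\operatorname{Re}u\ge0).$$
In particular, $h$ is bounded on the right half-plane.

The map $u\mapsto\sqrt{u^2-1}$ takes the right half-plane slit along $[0,1]$ onto the right half-plane, and takes the slit to $[-i,i]$. Seen from $u_0>1$, the slit therefore has harmonic measure $\frac2\pi\arcsin(1/u_0)\ge1/(2u_0)$. The maximum principle for $\log|h|$ gives $|h(u_0)|\le C\varepsilon^{1/(12u_0)}$. Thus
$$\mathrm{tr}(F_0G_0)\le C\varepsilon^{1/(12u_0)}+Ce^{-\lambda_0u_0/2}.$$
Choose $u_0=2+\sqrt{\log(1/\varepsilon)}$. ∎

## 4. Estimates on Small Singular Values

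Assume $\lambda>0$, so that $p\ge c\sqrt n$. Choose $\lambda_0$ with $\lambda_0\le\lambda_n/2$ for large $n$. Then short strings have length at most $p/2$. In the setting of Theorem 1.1(b), require also $\lambda_0<\gamma$, so that only the identity is short. In the setting of Theorem 1.1(a), put $B_0=I$.

Set
$$\varepsilon_n=e^{-\sqrt p},\qquad l=\lceil4\log_2n\rceil,\qquad m=N2^{-l}\asymp N/n^4.$$
A **modulus** is a function $\omega(\varepsilon)=C\exp(-c\log^\alpha(1/\varepsilon))$ on $(0,1]$, with $C,c,\alpha>0$. Sums, positive powers and compositions of moduli are bounded by moduli. Note that $\omega(\varepsilon_n)$ is eventually smaller than every power of $1/n$.

We will also need compressions of the $X_j$. Choose $l$ disjoint blocks of $\lfloor n/l\rfloor$ sites. Let $S_i$ be the string equal to $\mathrm{diag}(1,-1)$ on each site of the $i$th block and to the identity elsewhere. Then
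$$\Pi=I-\prod_{i\le l}\frac{I+S_i}2$$
is a diagonal projection of corank $m$. Let $\widehat X_j=\Pi X_j\Pi$. Functions of these matrices are formed on the range of $\Pi$ and extended by zero. The lemmas of Section 3 apply to them without change.

**Proposition 4.1 (Mesoscopic singular values).** *In either ensemble, let $M=B_0B(t)-z$ with $z\ne0$, or let $M$ be a fixed nonconstant polynomial in $X_1,\dots,X_d$ or in $\widehat X_1,\dots,\widehat X_d$. There is a modulus $\omega$ such that*
$$\delta(M,\varepsilon)\le\omega(\varepsilon)\qquad(\varepsilon_n\le\varepsilon\le1).$$

For an invertible matrix $Y$, put $\ell(Y)=\sum_{i\le m}\log^+s_i(Y^{-1})$.

**Proposition 4.2 (Smallest singular values).** *Let $M=B_0B(t)-z$ with $z\ne0$ in either ensemble, or $M=R(X)-z$ with $R$ nonconstant and $z\ne R(0)$ in the binomial ensemble. With probability at least $1-Cn^{-2}$, the matrix $M$ is invertible and $\ell(M)\le Cmn^3$.*

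### 4.1. Proof of Proposition 4.1

**Brownian motion.** The expansion (2.2) and the Itô isometry give $\|\mathcal NM\|_2\le C$. By Lemma 3.1 and (2.4), for every $\varepsilon\in(0,1]$,
$$\int_0^t\sum_\sigma w(\sigma)\|QB_0B(s)\sigma B(s,t)P\|_2^2\,ds\le C\varepsilon. \tag{4.1}$$

Keep only the times $s\ge t-h$, where $h=t\sqrt\varepsilon$. This use of a short final increment follows [5]. The matrix $\mathbb E[(B(s,t)-I)(B(s,t)-I)^*]$ commutes with every string. It is therefore a scalar, and it is at most $Ch$ by (2.2). By independence of increments, replacing $B(s,t)$ by $I$ and $B_0B(s)$ by $B_0B(t)$ changes each norm in (4.1) by at most $C\sqrt h$. Moreover $QB_0B(t)=zQ+QM$. It follows that
$$\tau(\eta(P^2)Q^2)=\sum_\sigma w(\sigma)\|Q\sigma P\|_2^2\le C(\varepsilon/h+h)\le C\sqrt\varepsilon.$$

For $\varepsilon\ge\varepsilon_n$, Lemma 3.2 bounds the short part of $P^2-\mathbb EP^2$ by $Ce^{-p/48}/\varepsilon\le C\varepsilon$. The matrix $\mathbb EP^2-\tau(P^2)I$ has no short part. Indeed, in case (a) it vanishes by invariance under conjugation by strings, and in case (b) only the identity is short. Lemma 3.3, with $F=P^2$, $G=Q^2$ and parameter $\sqrt\varepsilon$, now bounds $\delta(M,\varepsilon)^2$ by a modulus.

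**Polynomials.** We write $X$ for either tuple and prove the following statement by induction on $D$.

*There is a modulus $\omega_D$ such that, if $R$ has degree at most $D$, all its coefficients have absolute value at most $1$, and some coefficient of degree $D$ has absolute value $\beta$, then*
$$\beta\,\delta(R(X),\varepsilon)\le\omega_D(\varepsilon)\qquad(\varepsilon_n\le\varepsilon\le1). \tag{4.2}$$

For $D=0$, the left side is at most $\beta\varepsilon^2/(\beta^2+\varepsilon^2)\le\varepsilon$.

Let $D\ge1$, let the distinguished monomial be $x_jv$, and write $M=R(X)$ and $\delta=\delta(M,\varepsilon)$. Then
$$\nabla_{j,\sigma}M=\sqrt{w(\sigma)}\sum_{a=1}^kU_a\sigma V_a.$$
Here $a$ labels an occurrence of $x_j$ in a monomial of $R$, the matrix $V_a$ is the suffix, and $U_a$ is the prefix times the coefficient. Consider the positive block matrices
$$F=(V_aP^2V_b^*)_{a,b},\qquad G=(U_a^*Q^2U_b)_{a,b}.$$
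Since $\|\mathcal NM\|_2\le D\|M\|_2\le C$, Lemma 3.1 gives
$$k\,\tau(\eta(F)G)=\sum_\sigma w(\sigma)\Big\|\sum_aQU_a\sigma V_aP\Big\|_2^2\le C\varepsilon.$$

As before, the short part of $F-\mathbb EF$ has norm at most $C\varepsilon$. For the uncompressed tuple, the entries of $\mathbb EF$ are scalars. For the compressed tuple, they commute with every string that commutes with $S_1,\dots,S_l$. Hence they are linear combinations of products of the $S_i$. No such product other than $I$ is short, because $\gamma\lfloor n/l\rfloor\ge p/l-1\to\infty$.

Lemma 3.3 therefore applies. In the Hilbert space $L^2(\tau)\otimes L^2(\tau)$, it gives
$$\Big\|\sum_aQU_a\otimes V_aP\Big\|=\operatorname{Tr}(F_0G_0)^{1/2}\le\omega(\varepsilon)$$
for a modulus $\omega$, which we may take to be at least $\varepsilon^2$. Pairing the first tensor factor with $Q$, we obtain
$$\|R'(X)P\|_2\le\omega(\varepsilon),\qquad R'(X)=C_1^{-1}\sum_a\tau(Q^2U_a)V_a.$$
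The polynomial $R'$ is deterministic and has degree at most $D-1$. A suitable constant $C_1\ge1$ makes its coefficients at most $1$. Only the monomial $x_jv$ contributes to the coefficient of $v$, which thus has absolute value $\beta\delta/C_1$.

Put $\varepsilon'=\omega(\varepsilon)^{1/2}\ge\varepsilon$. We may assume $\varepsilon'\le1$, since $\beta\delta\le1$. Define $P'$ and $\delta'$ from $M'=R'(X)$ and $\varepsilon'$. The identity
$$I-P'=M'^*(M'M'^*+\varepsilon'^2)^{-1}M'$$
gives $\|P-P'P\|_2\le\varepsilon'$, and hence $\delta\le2\delta'+2\varepsilon'^2$. The induction hypothesis yields
$$(\beta\delta)^2\le2\beta\delta\delta'+2\varepsilon'^2\le2C_1\omega_{D-1}(\varepsilon')+2\omega(\varepsilon).$$
This proves (4.2). Dividing a polynomial by a large constant only increases $\delta$, so the proposition follows. ∎

### 4.2. Proof of Proposition 4.2 for Brownian Motion

The next lemma is a quantitative form of Hörmander's bracket condition.

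**Lemma 4.3.** *With probability at least $1-C/N$, we have $\sup_{s\le t}\|B(s)^{\pm1}\|\le N$ and, for all $Y\in\mathbb M_N$,*
$$\mathcal Q_t(Y):=\int_0^t\sum_\sigma w(\sigma)\big|\mathrm{tr}\big(\sigma B(s)^{-1}YB(s)\big)\big|^2ds\ge e^{-Cn^3}\mathrm{tr}|Y|^2.$$

*Proof.* The norm bound follows from Doob's inequality for the martingales $e^{-\zeta s/2}B(s)^{\pm1}$, whose squared Hilbert–Schmidt norms have mean at most $CN$.

Fix $Y$ with $\mathrm{tr}|Y|^2=1$. The process $Y_s=B(s)^{-1}YB(s)$ satisfies
$$dY_s=[Y_s,dW]+\tfrac\zeta2\sum_\sigma w(\sigma)[[Y_s,\sigma],\sigma]\,ds.$$
The drift is diagonal in the string basis and has norm at most $2\rho$. Put $y_\nu(s)=\mathbb E|\mathrm{tr}(\nu Y_s)|^2$. If $\sigma$ anticommutes with $\nu$, Itô's formula gives
$$y_\nu'\ge-4\rho\,y_\nu+4\rho\,w(\sigma)\,y_{\sigma\nu},$$
where products of strings are taken up to phase.

Any string of length at least two can be shortened by one by multiplying it with an anticommuting string of length two. To do so, match its Pauli matrix at one site of its support and take a different Pauli matrix at another. Start from a string with $y_\nu(0)\ge N^{-2}$ and apply at most $n-1$ such steps. Integrating the differential inequalities and using (2.1), we find
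$$\mathbb E\mathcal Q_h(Y)\ge h^ne^{-Cn^2}\qquad(h\le1).$$

Write $\mathcal Q_h(Y)=|V|^2$, where $V=(\mathrm{tr}\,\sigma Y_s)_{s\le h,\sigma}$ takes values in $L^2(ds\otimes w)$. Iterating the linear equation for $Y_s$ shows that the $k$th chaos of $V$ has $L^2$ norm at most $(Ch)^{(k+1)/2}$. Take $h=e^{-C_2n^2}$ with $C_2$ large. Hypercontractivity gives
$$\|V\|_{L^4}\le3^{n/2}\|V\|_{L^2}+\sum_{k\ge n}3^{k/2}(Ch)^{(k+1)/2}\le2\cdot3^{n/2}\|V\|_{L^2}.$$
By the Paley–Zygmund inequality, $\mathcal Q_h(Y)\ge e^{-Cn^3}$ with probability at least $9^{-n}/64$.

Apply this conditionally on the past in each of $\lfloor t/h\rfloor$ consecutive time intervals. Except with probability $\exp(-c9^{-n}/h)$, some interval $[s,s+h]$ contributes at least $e^{-Cn^3}\mathrm{tr}|Y_s|^2$ to $\mathcal Q_t(Y)$. On the norm event, $\mathrm{tr}|Y_s|^2\ge N^{-4}$, and $\mathcal Q_t^{1/2}$ is a seminorm with Lipschitz constant at most $CN^2$. It therefore suffices to take a union bound over a net of the unit sphere of mesh $e^{-C_3n^3}$, with $C_3$ large. The net has $\exp(CN^2n^3)$ points, and $N^2n^3=o(9^{-n}/h)$. ∎

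Suppose that the event of Lemma 4.3 holds and that $s_N(M)\le\varepsilon\le|z|/2$. Let $u,v$ be left and right unit singular vectors for $s_N(M)$. They are eigenvectors of $Q$ and $P$, respectively, with eigenvalue at least $1/2$. Since $u^*B_0B(t)=zu^*+u^*M$, we have $|u^*B_0|\ge|z|/(2N)$. Hence $Y=B(t)vu^*B_0$ satisfies $\mathrm{tr}|Y|^2\ge N^{-C}$. Also,
$$u^*B_0B(s)\sigma B(s,t)v=\operatorname{Tr}\big(\sigma B(s)^{-1}YB(s)\big).$$
The random variable whose expectation is bounded in (4.1) is therefore at least $e^{-Cn^3}$. Markov's inequality gives
$$\mathbb P(s_N(M)\le\varepsilon)\le\varepsilon e^{Cn^3}+C/N.$$
Taking $\varepsilon=e^{-2Cn^3}$ proves the proposition in this case. ∎

### 4.3. Proof of Proposition 4.2 for Polynomials

**Step 1: linearization.** Since $z\ne R(0)$, there is a pencil of fixed size such that
$$L(x)=I-\sum_jb_j\otimes x_j=\mathcal U(x)\,\mathrm{diag}(R(x)-z,1,\dots,1)\,\mathcal V(x),$$
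where $\mathcal U,\mathcal V$ and their inverses are matrix polynomials; see [17, Section 2.1]. After a constant change of basis, the $b_j$ are block upper triangular, and in each diagonal block they either vanish or act irreducibly. Denote the diagonal pencils by $L_i$.

Evaluated at $X$ or $\widehat X$, these pencils are almost surely invertible, since their determinants are polynomials equal to $1$ at the origin. The matrix $L_i^{-1}$ is a block of $L^{-1}$. Moreover, $L$ is a product of unipotent triangular pencils and of the $L_i$ padded by identities. Finally, $\ell(Y)=\log\max_{0\le a\le m}\|\wedge^aY^{-1}\|$ is subadditive under products. Hence, on tuples of norm at most $N$,
$$s_a(L_i^{-1})\le N^C\max\{1,s_a((R-z)^{-1})\},\qquad\ell(R-z)\le\sum_i\ell(L_i)+Cmn. \tag{4.3}$$
It suffices to treat one nonzero irreducible block. We rename it $L$, call its coefficients $b_j$, and let $k$ be its size.

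**Step 2: conditioning.** Separate the term $A=[n]$ in (1.1), writing $X_j=X_j'+\gamma^{n/2}G_j$ with $G_j$ a GUE matrix. Condition on all $X_j'$ and $\Pi G_j\Pi$. This determines $\widehat X$.

Let $r=\lfloor N/n^5\rfloor$. By Markov's inequality and Proposition 4.1, the following hold with probability at least $1-Cn^{-2}$: the matrices $X_j'$ and $\widehat X_j$ have norm at most $N$, and $R(\widehat X)-z$ has at most $r$ singular values below $\varepsilon_n$. We fix such a realization. By (4.3), $L(\widehat X)$ has at most $r$ singular values below some $\varepsilon_*=N^{-C}$.

Define $\operatorname{Det}Y=\prod_a\max(s_a(Y),\varepsilon_*)$. Raising the small singular values to $\varepsilon_*$ gives a matrix $E$, of rank at most $r$ and norm at most $1$, such that
$$|\det(L(\widehat X)-E)|=\operatorname{Det}L(\widehat X).$$

**Step 3: a favourable border.** By Burnside's theorem, the $b_j$ generate $\mathbb M_k$. We can therefore choose $k^2$ words $v$ of length at least two whose values $v(b)$ form a basis of $\mathbb M_k$. Write $E=\sum_vv(b)\otimes E_v$. Each $E_v$ is a linear combination of the blocks of $E$. It thus factors as $E_v'E_v''$ through $\mathbb C^{k^2r}$, with factors of bounded norm.

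We extend $\widehat X$ to a tuple $\widetilde X$ of complex $N\times N$ matrices. For each chosen word $v=x_{j_1}\cdots x_{j_e}$, reserve copies $H_1,\dots,H_{e-1}$ of $\mathbb C^{k^2r}$ in $\ker\Pi$, with all reserved spaces mutually orthogonal. There is room because $r=o(m)$. Insert the following blocks, and set all other new entries to zero:

- in $\widetilde X_{j_e}$, the map $E_v'':\operatorname{ran}\Pi\to H_{e-1}$;
- in $\widetilde X_{j_a}$ for $1<a<e$, the identity $H_a\to H_{a-1}$;
- in $\widetilde X_{j_1}$, the map $E_v':H_1\to\operatorname{ran}\Pi$.

The block of $L(\widetilde X)$ on $\mathbb C^k\otimes\ker\Pi$ is unipotent. Expanding its inverse as a finite geometric series shows that its Schur complement is $L(\widehat X)-E$. Hence
$$|\det L(\widetilde X)|=\operatorname{Det}L(\widehat X).$$

**Step 4: a random border is almost as good.** Let $\xi$ be the vector of standard real Gaussian coordinates of the $G_j$ that remain random. They occupy $m$ rows and $m$ columns, so $f(\xi)=\det L(X)$ is a polynomial of degree at most $D=2km$.

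The tuple $\widetilde X$ corresponds to a complex point $\xi_*$ with $|\xi_*|\le N^C\gamma^{-n/2}\le e^{Cn\log n}$. The Hermite expansion of $f$ has at most $(1+dN^2)^D$ terms, and each normalized Hermite polynomial in it has modulus at most $(|\xi_*|+\sqrt D)^D$ at $\xi_*$. Therefore
$$(\mathbb E|f(\xi)|^2)^{1/2}\ge e^{-Cmn\log n}|f(\xi_*)|.$$
The Carbery–Wright inequality with $u=N^{-2}$ shows that, with conditional probability at least $1-C/N$,
$$\log|\det L(X)|\ge\log\operatorname{Det}L(\widehat X)-Cmn\log n.$$

Outside an event of probability $C/N$, all $\|X_j\|\le N$. The matrices $L(X)$ and $L(\widehat X)\oplus I$ differ by rank at most $2km$, so interlacing shows that their values of $\log\operatorname{Det}$ differ by at most $Cmn$. Consequently
$$\ell(L(X))\le\log\frac{\operatorname{Det}L(X)}{|\det L(X)|}+m\log\frac1{\varepsilon_*}\le Cmn\log n.$$
The second inequality in (4.3) completes the proof. ∎

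## 5. Convergence of Eigenvalues

*Proof of Theorems 1.1 and 1.2.* Constant polynomials require no argument. Otherwise, let $M_n$ be the matrix in question and $M_\infty$ its limit. Fix $z\ne0$ in the Brownian case, or $z\ne R(0)$ in the polynomial case, and put
$$U_n(\varepsilon)=\tfrac12\mathrm{tr}\log(|M_n-z|^2+\varepsilon^2).$$
Since $U_n'(\varepsilon)=\mathrm{tr}(P)/\varepsilon$, Proposition 4.1 gives
$$0\le\mathbb EU_n(\varepsilon)-\mathbb EU_n(\varepsilon_n)\le\int_0^\varepsilon\sqrt{\omega(u)}\,\frac{du}u\qquad(\varepsilon_n\le\varepsilon\le1).$$
The integral tends to zero with $\varepsilon$. By (2.3), it follows that $\mathbb EU_n(\varepsilon_n)\to\tau_\infty\log|M_\infty-z|$.

Next, $\nabla_{j,\sigma}U_n(\varepsilon)=\operatorname{Re}\mathrm{tr}(S\,\nabla_{j,\sigma}M_n)$ for a matrix $S$ with $\|S\|\le1/\varepsilon$. The Poincaré inequality, the regularity of $M_n$ and Parseval's identity give
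$$\operatorname{Var}U_n(\varepsilon_n)\le C\varepsilon_n^{-2}\max_\sigma w(\sigma)\le Ce^{2\sqrt p-p/24}.$$
This is summable in $n$, so $U_n(\varepsilon_n)$ converges almost surely to the same limit.

By Proposition 4.1, with probability at least $1-Cn^{-2}$ the matrix $M_n-z$ has at most $m$ singular values below $\sqrt{\varepsilon_n}$. On this event and that of Proposition 4.2,
$$0\le U_n(\varepsilon_n)-U_n(0)\le\varepsilon_n+\frac{m+\ell(M_n-z)}N\le\frac Cn.$$
By the Borel–Cantelli lemma and Fubini's theorem, almost surely the logarithmic potentials of $\mu_{M_n}$ converge to that of $\mu_{M_\infty}$ at almost every $z$.

Lemma 3.2 also shows that $\sup_n\mathrm{tr}|M_n|^2<\infty$ almost surely. By Schur's inequality $\int|z|^2d\mu_Y\le\mathrm{tr}|Y|^2$, the measures are tight and their potentials are bounded in $L^2_{\rm loc}(\mathbb C)$. The potentials therefore converge in $L^1_{\rm loc}(\mathbb C)$. Taking Laplacians gives weak convergence. ∎

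## 6. Failure Below the Threshold

In this section $(\rho,\zeta)=(1,0)$. We apply Schur's inequality after a similarity transformation.

### 6.1. Proof of Theorem 1.3

Let $Z=W(t)/\sqrt t$ and $K=[Z,Z^*]/\lambda_n$, and recall the iterated integrals $I_k$ from (2.2). Write $\mathrm{ad}_KY=[K,Y]$.

**Lemma 6.1.** *There is an absolute constant $C$ such that, for all $j\ge0$ and $k\ge1$,*
$$\|\mathrm{ad}_K^jI_k\|_2\le C^{j+k}\,t^{k/2}\,j!.$$

*Proof.* Expand $\lambda_n^j\,\mathrm{ad}_K^jI_k$ in strings. Its matrix terms are
$$\big[[\alpha_j,\beta_j],\big[\cdots\big[[\alpha_1,\beta_1],\sigma_1\cdots\sigma_k\big]\cdots\big]\big].$$
Such a term has norm at most $4^j$. It vanishes unless, for each $i$, the supports of $\alpha_i$ and $\beta_i$ meet, and one of them meets the support of some $\sigma_a$ or of an earlier $\alpha$ or $\beta$.

Apply Wick's formula to the squared norm. There are $2k$ *outer* positions, coming from $I_k$ and $I_k^*$, and $2j$ couples of *inner* positions, coming from $K$. A pairing $\pi$ has $r=k+2j$ chords, each carrying an independent string of law $w$ and a time in $[0,t]$. The $k$ positions of the Itô integral $I_k$ lie on distinct chords and have ordered times. After the normalization of $Z$, the time integrals thus contribute at most $t^k/k!$. Hence
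$$\|\mathrm{ad}_K^jI_k\|_2^2\le\frac{16^jt^k}{\lambda_n^{2j}k!}\sum_\pi\mathbb P(\mathcal E_\pi), \tag{6.1}$$
where $\mathcal E_\pi$ is the event that both nested commutators are nonzero.

Form a multigraph on the chords by joining the chords through each inner couple. Its components are $k$ paths, which end at outer positions and may be single vertices, and some number $c(\pi)$ of cycles. On $\mathcal E_\pi$, every edge joins strings with intersecting supports. Moreover, every cycle is connected to a path through further intersections of supports.

Delete a fixed edge from each cycle. On $\mathcal E_\pi$ we can then add one edge leaving each cycle so as to obtain a forest with $2j$ edges, all of which join strings with intersecting supports.

Let $py_v$ be the length of the string on chord $v$. Given the lengths, the supports are independent and uniform. Removing leaves one at a time shows that a specified forest has this intersection property with conditional probability at most $\prod_{uv}\lambda_ny_uy_v$.

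Put $\Sigma=\sum_vy_v$, and let $\Sigma_O$ be the corresponding sum over a cycle $O$. The original multigraph has degrees at most two, so the product of $y_uy_v$ over its remaining edges is at most $e^{2\Sigma}$. Summing over the choices of added edges gives a further factor of at most
$$\prod_O(\Sigma_O\Sigma)\le e^\Sigma\Sigma^{c(\pi)}\le r^{c(\pi)}e^{2\Sigma}.$$
The $y_v$ are independent, and $\mathbb Ee^{4y_v}\le\mathbb Ee^{4|\mathbf A|/p}\le C$. Therefore
$$\mathbb P(\mathcal E_\pi)\le C^r\lambda_n^{2j}r^{c(\pi)}.$$

To sum over $\pi$, first pair the outer positions and then insert the inner couples one at a time. A new couple either closes on itself, creating a cycle, or is inserted into an existing chord in one of two orientations. This gives
$$\sum_\pi r^{c(\pi)}=(2k-1)!!\prod_{i=0}^{2j-1}(r+2k+2i)\le2^kk!\,(3r)^{2j}.$$
Substitute into (6.1) and use $r^{2j}\le(2j)!\,e^r\le4^j(j!)^2e^r$. ∎

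For real $u$ with $|u|$ below an absolute constant, the lemma lets us sum the series $e^{uK}I_ke^{-uK}=\sum_ju^j\mathrm{ad}_K^jI_k/j!$ in $L^2$. Since $I_1=\sqrt t\,Z$ and $\tau(Z^*[K,Z])=\tau(K[Z,Z^*])$, we obtain
$$\|e^{uK}I_ke^{-uK}\|_2\le(C\sqrt t)^k,\qquad\|e^{uK}Ze^{-uK}\|_2^2=1+\frac{2u}{\lambda_n}\|[Z,Z^*]\|_2^2+O(u^2),$$
with absolute constants. Let $\mathbf A'$ be an independent copy of $\mathbf A$. In both ensembles $\mathbb P(\mathbf A\cap\mathbf A'=\varnothing)\le e^{-\lambda_n}$. By Section 2.2, for $\lambda_n\le1$,
$$\|[Z,Z^*]\|_2^2=2\big(1-\mathbb E4^{-|\mathbf A\cap\mathbf A'|}\big)\ge\tfrac32(1-e^{-\lambda_n})\ge\lambda_n/2.$$
A small fixed negative $u$ therefore gives $\|e^{uK}Ze^{-uK}\|_2^2\le1-2c$. For small $t$, it follows that
$$\|e^{uK}(B(t)-I)e^{-uK}\|_2\le\sqrt{(1-2c)t}+Ct\le\sqrt{(1-c)t}.$$
Conjugation preserves eigenvalues, so Schur's inequality proves both assertions. ∎

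### 6.2. Initial Conditions

**Proposition 6.2.** *Suppose $\gamma\to0$, and fix $t>0$. There are deterministic invertible contractions $B_0$ such that $\mu_{B_0B(t)}\to\delta_0$ in probability, while*
$$\liminf_n\tau\log(|B_0B(t)|^2+\varepsilon^2)\ge0\qquad\text{for every }\varepsilon>0.$$
*In particular, no bounded limit of $B_0B(t)$ in $*$-distribution has Brown measure $\delta_0$.*

*Proof.* Index the standard basis by $x\in\{\pm1\}^n$, and put $h(x)=p^{-1/2}\sum_ix_i$. Let $K$ be the diagonal matrix obtained by truncating $h$ to $[-1/\gamma,1/\gamma]$.

On diagonal matrices, $\eta$ averages over the point $x'$ obtained by resampling the coordinates in $\mathbf A$. Write $h(x')=(1-\gamma)h(x)+\xi$. Bernstein's inequality in the binomial ensemble, and Hoeffding's inequality in the local ensemble, give $\mathbb Ee^{2|\xi|}\le C$ uniformly in $x$. For $\gamma\le1/2$ we have $|K(x')-K(x)|\le2+|\xi|$. Thus $e^K\eta(e^{-2K})e^K\le C$, and Itô's formula gives
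$$\|e^KB(t)e^{-K}\|_2^2\le e^{Ct}.$$

List the basis vectors in increasing order of $h$, and move each one back cyclically by $\lfloor\gamma^{1/4}N\rfloor$ places. An interval of length $\gamma^{-1/8}$ contains at most a fraction $C\gamma^{3/8}$ of the values of $h$, and truncation affects at most a fraction $\gamma$. This permutation therefore lowers $K$ by at least $\gamma^{-1/8}$ on all but $o(N)$ basis vectors.

Multiply the exceptional columns of the permutation matrix by $e^{-3/\gamma}$, and call the result $B_0$. Then $\|e^KB_0e^{-K}\|\to0$, so Schur's inequality gives $\mathbb E\int|z|^2d\mu_{B_0B(t)}\to0$.

On the other hand, $B_0$ differs from a unitary matrix by $o(1)$ in $\|\cdot\|_4$. Hence
$$\tau\log(|B_0B(t)|^2+\varepsilon^2)\ge\tau\log|B(t)|^2-o(1).$$
Finally, $\tau\log|B(t)|^2=0$ because $\det B(t)=\exp\operatorname{Tr}W(t)$. ∎
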